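\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\zz{\mathbf{Z}}
\def\qq{\mathbf{Q}}
\def\cc{\mathbf{C}}
\def\ff{\mathbf{F}}
\def\calc{\mathcal{C}}
\def\calg{\mathcal{G}}
\def\cala{\mathcal{A}}
\def\caln{\mathcal{N}}
\def\calw{\mathcal{W}}
\def\calk{\mathcal{K}}
\def\calr{\mathcal{R}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}\quad}

\begin{document}

\title{Unique factorization and four--torsion\\ in the knot concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Modulo a geometrically defined subgroup, on which the Cochran--Orr--Teichner
signature obstructions of all orders vanish, the classical knot concordance
group is shown to be $\zz^\infty\oplus\zz_2^\infty$. The same holds for the
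group of algebraically slice knots. In particular neither quotient has an
element of order four. The reason is that concordance classes factor into
atoms, and atoms can cancel only in pairs.
\end{abstract}

Let $\calc$ be the concordance group of knots in $S^3$, in either the smooth
or the locally flat category, and let $\cala$ be the kernel of its projection
onto Levine's group
$\calg\cong\zz^\infty\oplus\zz_2^\infty\oplus\zz_4^\infty$~\cite{le}.
Fox and Milnor~\cite{fm} asked whether $\calc$ has torsion of order other than
two. This is still open, as is the existence of infinitely divisible elements.
Livingston~\cite{li2} split a copy of $\zz$ off the smooth group $\cala$, and
Hom~\cite{ho} split off $\zz^\infty$. Livingston and Naik~\cite{ln1,ln2}
proved that many knots of order four in $\calg$ have infinite order in $\calc$.
Cochran, Orr and Teichner~\cite{cot} found an infinite sequence of signature
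obstructions to slicing, and methods built on these give subgroups
$\zz^\infty$ and $\zz_2^\infty$ arbitrarily deep in
$\cala$~\cite{chl1,chl2}. Those results concern particular families of knots.
The following theorems concern all of them.

Write $A_K$ for the rational Alexander module of $K$. Call $K$
\emph{detachable} if there is a concordance from $K$ to some knot $K'$ such
that the images of $A_K$ and $A_{K'}$ in the rational Alexander module of the
concordance exterior intersect in $0$. Slice knots are detachable: take $K'$ to
be the unknot. Let $\caln\subset\calc$ consist of the classes of detachable
knots.

\begin{theorem}\label{main}
The set $\caln$ is a subgroup of $\cala$, and
\[
\calc/\caln\;\cong\;\cala/\caln\;\cong\;\zz^\infty\oplus\zz_2^\infty .
\]
In particular, if $K$ has finite order in $\calc$ then $2K\in\caln$, and if the
order is odd then $K\in\caln$.
\end{theorem}

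\begin{theorem}\label{rho}
A detachable knot has vanishing von Neumann $\rho$--invariants of all orders,
in the sense of Cochran, Orr and Teichner.
\end{theorem}

Theorem~\ref{main} comes from a unique factorization property,
Proposition~\ref{pairs}. Its simplest case reads as follows. For ribbon sums of
fibered knots, cancellation in pairs is due to Miyazaki~\cite{mi}.

\begin{theorem}\label{irred}
Let $K_1,\dots,K_n$ have nonconstant irreducible Alexander polynomials, and let
$W$ be the exterior of any slice disk for $K_1\#\cdots\#K_n$. Then the indices
fall into pairs $\{i,j\}$ so that the kernel of
$\bigoplus A_{K_i}\to H_1(W;\qq[t^{\pm1}])$ is a direct sum of graphs of
isomorphisms $A_{K_i}\to A_{K_j}$. For each pair, $K_i\#K_j$ is detachable.
\end{theorem}

\begin{corollary}\label{div}
Suppose $2K\notin\caln$; by Theorem~\ref{main} this holds whenever $K$ has
order four in $\calg$. Then some homomorphism $\calc\to\zz$ is nonzero on $K$,
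no integer greater than the genus of $K$ divides $K$ in $\calc$, and every knot
concordant to $nK$ has genus at least $|n|$.
\end{corollary}

The proof treats slice disks as Lagrangian relations which can be composed;
compare~\cite{ct} for tangles. Composing them, and rotating summands as in
twist spinning~\cite{ze}, we show that any cancellation other than a pairing
would produce a relation of the form $(x,x,x,x,2x)$. That relation is excluded
using signatures twisted by finite Heisenberg groups, in which the longitude
survives. The idea of obstructing torsion by showing that a signature is not
an integer comes from~\cite{ln1}.

\runin{Lagrangians from slice disks}
Let $X_K$ be the exterior of $K$ and $M_K$ its zero--surgery. A subscript
$\infty$ denotes the infinite cyclic cover. By Milnor~\cite{mil}, the cup
product on $H^1((M_K)_\infty;\qq)$ makes $A_K$ a symplectic vector space over
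$\qq$. The deck transformation $t$ is an isometry and $t-1$ is invertible. A
\emph{Lagrangian} is a submodule $L$ with $L=L^\perp$. If $W$ is a slice disk
exterior for $K$, the kernel of $A_K\to H_1(W_\infty;\qq)$ is a
Lagrangian~\cite{mil}. We call such Lagrangians \emph{geometric}.

View knots as knotted arcs in a ball, so that $A_{K\#J}=A_K\oplus A_J$ and
$-K$ is the reflection of $K$ that interchanges the ends. A bar over a
symplectic module reverses the sign of its form. We identify $A_{-K}$ with
$\overline{A}_K$ by the \emph{negative} of the map induced by the reflection.
The kernel for the standard ribbon disk of $K\#-K$ is then the diagonal.

The \emph{contraction} of $S\subset A\oplus B\oplus\overline B$ is
$\{x : (x,y,y)\in S\text{ for some }y\}\subset A$. This is symplectic
reduction, so it commutes with $\perp$. The \emph{composition} of
$S\subset A\oplus B$ and $S'\subset\overline B\oplus A'$ is the contraction of
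$S\oplus S'$.

Geometric Lagrangians are preserved by direct sums and by negating all the
knots. They are preserved by reordering summands, since sliding one summand
along another conjugates its group by a longitude, which acts trivially on the
Alexander module. A full rotation of a summand about its axis acts on its module
by $t^{\pm1}$, so the graph of $t$ in $A_K\oplus\overline A_K$ is geometric.
Finally, they are preserved by contraction. Indeed, given a slice disk for
$K\#J\#-J$ with exterior $W$, stack it with the standard concordance to $K$.
By Mayer--Vietoris, the module of the new exterior is $H_1(W_\infty;\qq)$ modulo
the image of the diagonal of $A_J\oplus\overline A_J$.

For a submodule $S$ of a symplectic module $A$, put
\[
c(S)=\{(x+y,\;x+ty) : x\in S,\ y\in S^\perp\}\subset A\oplus\overline A .
\]
This is a Lagrangian, since it is isotropic and $(x,y)\mapsto(x+y,x+ty)$ is
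bijective. If $S$ is isotropic then $c(S)\supset S\oplus S$, with equality when
$S$ is a Lagrangian. Call $S\subset A_K$ \emph{admissible} if $c(S)$ is
geometric for $K\#-K$. Thus geometric Lagrangians are admissible.

\begin{lemma}\label{closure}
{\rm(a)} The zero submodule and the whole module are admissible, as are the
diagonal and the graph of $t$ in $A\oplus\overline A$.

{\rm(b)} Admissibility is preserved by direct sums, by reordering summands, by
reversing all signs, and by contraction.

{\rm(c)} If $S$ is admissible, so are $S^\perp$ and $c(S)$.
\end{lemma}

\begin{proof}
The Lagrangians $c(A)$ and $c(0)$ are the diagonal and the graph of $t$. Both
are geometric, hence admissible, which gives (a). Likewise $c(S)$ is admissible
if $S$ is. In (b) only contraction needs comment. Contract $c(S)$ in both of its
blocks. Now $x+y$ and $x+ty$ both lie in $A\oplus(\text{diagonal})$ exactly when
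$x$ and $y$ do, and contraction commutes with $\perp$. So the result is $c(S')$,
where $S'$ is the contraction of $S$. Lastly, reverse the signs in $c(S)$, swap
its blocks and apply $t$ to the second. This yields the geometric Lagrangian
$\{(ty+x,\,ty+tx)\}=c(S^\perp)$.
\end{proof}

Composing with $0$ or with a whole module shows that we may also
\emph{restrict} an admissible submodule, by setting a coordinate to zero, or
\emph{project} it, by forgetting a coordinate.

\emph{A knot $K$ is detachable if and only if $A_K$ has an admissible
Lagrangian.} To see this, regard a concordance from $K$ to $K'$ as a slice disk
for $K\#-K'$. The two images meet in $0$ exactly when its kernel has the form
$L\oplus L'$. In that case $L$ is a Lagrangian, admissible by restriction.
Conversely, if $L$ is an admissible Lagrangian, then $L\oplus L$ is the kernel
for a concordance from $K$ to itself.

\runin{Pieces and atoms}
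For a submodule $D$ with radical $Z=D\cap D^\perp$, let
\[
e_D=\{(x,y)\in D\oplus D : x-y\in Z\}.
\]
A \emph{piece} is a pair $(K,D)$ with $D\subset A_K$ and
$e_D\subset A_K\oplus\overline A_K$ admissible. We denote it by its symplectic
module $V=D/Z$, and write $\overline V$ for $(-K,D)$. Each $A_K$ is a piece, and
a direct sum of pieces is a piece for the connected sum. A submodule
$S\subset V$ is \emph{admissible} if its preimage $\tilde S\subset D$ is.

Lemma~\ref{closure} holds for pieces. For (a), restrict or project $e_D$, or
compose it with the graph of $t$. The operations in (b) commute with taking
preimages. For (c), the preimages of $S^\perp$ and $c(S)$ are
$\tilde S^\perp\cap D$ and $c(\tilde S)\cap(D\oplus D)$. These result from
composing $\tilde S^\perp$ and $c(\tilde S)$ with $e_D$ in each coordinate.
Note also that if $U\subset V$ and $e_U$ is admissible, then
$U/(U\cap U^\perp)$ is the piece $(K,\tilde U)$.

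Declare pieces $V$ and $V'$ equivalent if $V\oplus\overline V'$ has an
admissible Lagrangian. By Lemma~\ref{closure} this is an equivalence relation,
and the classes form an abelian group $\calw$ with $-V=\overline V$. The
assignment $K\mapsto A_K$ is a homomorphism $\calc\to\calw$ with kernel $\caln$.
So $\caln$ is a subgroup and
\[
\calc/\caln\subset\calw .
\]
Also $\caln\subset\cala$, because $K$ is algebraically slice when $A_K$ has a
Lagrangian~\cite{le}.

The \emph{rank} of a submodule $R\subset V\oplus V'$ is the dimension of
$\mathrm{pr}_V(R)/(R\cap V)$, a module isomorphic to
$\mathrm{pr}_{V'}(R)/(R\cap V')$. A nonzero piece $V$ is an \emph{atom} if it has
no nonzero admissible isotropic submodule and, for every piece $V'$, every
admissible $R\subset V\oplus V'$ has rank $0$ or $\dim V$.

\begin{lemma}\label{atoms}
In $\calw$, every piece $V$ is a sum of atoms of total dimension at most
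$\dim V$.
\end{lemma}

\begin{proof}
Induct on dimension. Suppose first that $S\ne0$ is admissible and isotropic.
Then $c(S)=\{(u,v)\in S^\perp\oplus S^\perp : v-tu\in S\}$, and composing with
the graph of $t^{-1}$ gives $e_{S^\perp}$. So $S^\perp/S$ is a smaller piece.
It is equivalent to $V$, by the Lagrangian that $e_{S^\perp}$ defines.

Suppose there is no such $S$. Then every admissible $S\subset V$ is
nondegenerate, since restricting $c(S)$ gives the isotropic submodule
$S\cap S^\perp$. If $V\neq0$ is not an atom, choose an admissible $R$ of rank
strictly between $0$ and $\dim V$. Put $P=\mathrm{pr}_V(R)$ and $Q=R\cap V$.
Both are admissible, so there is an orthogonal splitting
$V=Q\oplus U\oplus P^\perp$ with $0\ne U\ne V$. Let $q,q'$ range over $Q$, let
$u,u'$ range over $U$, and let $w,w'$ range over $P^\perp$. Composing $R$ with
its sign reversal gives $R_0=\{(q+u,\,q'+u)\}$, and
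$R_0^\perp=\{(w+u',\,w'+u')\}$. Hence $c(R_0)$ consists of the vectors
\[
(q+u+w+u',\quad q'+u+w'+u',\quad q+u+tw+tu',\quad q'+u+tw'+tu').
\]
Setting the last coordinate to zero forces $q'=w'=0$ and $u=-tu'$. What remains,
after renaming $(1-t)u'$ as $u$, is the admissible submodule
\[
R_1=\{(q+w+u,\;u,\;q+tw)\}\subset V\oplus\overline V\oplus\overline V .
\]
Restricting its third coordinate gives $e_U$. Restricting its second gives the
graph of an isometry of $U^\perp$, and composing this with its sign reversal
gives $e_{U^\perp}$. So $U$ and $U^\perp$ are smaller pieces. Since $R_1$ is a
Lagrangian of $V\oplus\overline U\oplus\overline{U^\perp}$, we have
$V=U+U^\perp$ in $\calw$.
\end{proof}

\runin{Heisenberg signatures}
The submodule in the next statement is isotropic, because $4\cdot1^2=2^2$.

\begin{proposition}\label{heis}
If $V$ is a nonzero piece, then
$\{(x,x,x,x,2x) : x\in V\}\subset V^4\oplus\overline V$ is not admissible.
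\end{proposition}

\begin{proof}
Suppose it is. Write $V=(K,D)$, $A=A_K$ and $J=4K\#-K$. There is then a slice
disk for $J\#-J$, with exterior $W$, whose Lagrangian $L$ contains
$(x,x,x,x,2x;\,0)$ and $(0;\,x,x,x,x,2x)$ for all $x\in D$. Since $L$ is
isotropic, every $(y_1,\dots,y_{10})\in L$ satisfies
\begin{equation}\label{lin}
y_1+y_2+y_3+y_4-2y_5\in D^\perp,\qquad y_6+y_7+y_8+y_9-2y_{10}\in D^\perp .
\end{equation}

\emph{Step 1: reduction modulo $p$.}
For $Y=X_K$ or $W$, the module $H_1(Y_\infty;\zz)$ is finitely generated over
$\zz[t^{\pm1}]$ and is killed by a nonzero polynomial. So after inverting some
integer $N$ it is free of finite rank over $\zz[1/N]$. Hence the forms, maps,
kernels and subspaces above all have good reduction modulo all but finitely many
primes. Fix such a prime $p$, larger than $3$, $\dim A$ and
$\dim H_1(W_\infty;\qq)$, and indicate reduction by a subscript $p$.

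Put $T=t^p$. The unipotent part of $t$ has trivial $p$th power, so $T$ acts
semisimply on $A_p$ and on $H_1(W_\infty;\ff_p)$. Also $T-1=(t-1)^p$ is
invertible. Choose a $T$--invariant complement $B$ to $Z_p$ in $D_p$. It is
nonzero, and the symplectic form restricts to a nondegenerate form $\omega$ on
it. Let $\varphi\colon A_p\to B$ be the orthogonal projection. It commutes with
$T$ and kills $D_p^\perp$.

\emph{Step 2: representations.}
Let $H=B\times\ff_p$ be the Heisenberg group, with product
\[
(b,s)(b',s')=(b+b',\,s+s'+\tfrac12\omega(b,b')).
\]
Let $G=H\rtimes\zz$, where the generator $T$ of $\zz$ acts by
$(b,s)\mapsto(Tb,s)$. Thus $G$ is a central extension of $B\rtimes\zz$ by
$\ff_p$.

Let $Y$ be a knot or slice disk exterior with meridian $\mu$, and let $Y'$ be
its $p$--fold cyclic cover. A $T$--equivariant linear map
$H_1(Y_\infty;\ff_p)\to B$ defines a homomorphism $\pi_1(Y')\to B\rtimes\zz$ with
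$\mu^p\mapsto T$. Since $T-1$ is invertible on
$\tilde H_*(Y_\infty;\ff_p)$, the space $Y'$ is an $\ff_p$--homology circle, with
first homology generated by $\mu^p$. So the homomorphism has a \emph{unique}
lift to $G$ with $\mu^p\mapsto T$.

Apply this to $X_K$ and $c\varphi$, for $c\in\ff_p^\times$. The longitude is
$\prod[a_i,b_i]$, where the $a_i,b_i$ are standard generators of a Seifert
surface. It therefore maps to the central element
\[
c^2\theta,\qquad\text{where }\theta=\sum\omega(\varphi a_i,\varphi b_i).
\]
The bivector $\sum a_i\wedge b_i$ represents the cup product. So, up to sign, it
equals $\sum e_i\wedge f_i$ for any symplectic basis of $A_p$. Using a basis
adapted to $B\oplus B^\perp$ gives $\theta=\pm\frac12\dim B$, which is nonzero
in $\ff_p$.

By the Stone--von Neumann theorem, $H$ has a unique irreducible unitary
representation $\alpha$ in which $(0,s)$ acts by $e^{2\pi is/p}$. By uniqueness
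it extends to $G$, and we may scale $\alpha(T)$ to have finite order. The
operators $\alpha(b,0)$ form a basis of $\mathrm{End}(\alpha)$. Conjugation by
$\alpha(T)$ permutes them and fixes only the identity. Hence
$|\mathrm{tr}\,\alpha(T)|^2=1$, a special case of Howe's
formula~\cite{how}. The trace is thus not $p$ times an algebraic integer, so
\emph{some eigenvalue $\zeta$ of $\alpha(T)$ has multiplicity $m$ prime to $p$.}

\emph{Step 3: signatures.}
Let $Y$ be $X_K$, $W$ or $M=\partial W$, equipped with a representation as in
Step~2 (restricted from $W$ in the case of $M$). Then $\alpha$ is a local system
on $Y_\infty$, and $T$ acts on its cohomology. We choose the direction of the
action so that it is $\alpha(T)$ on $H^0$ of the lift of the meridian.

This cohomology is finite dimensional, by the argument of Casson and
Gordon~\cite{cg}. Namely, $H_*(Y_\infty;\ff_p)$ is finite dimensional, and
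$\ff_p[H]$ is an iterated extension of trivial modules. So the $H$--cover
$\hat Y$ of $Y_\infty$ has finite dimensional $\ff_p$--homology. Its chain
complex is equivalent to a finite free complex over $\zz[T^{\pm1}]$. That complex
is acyclic over $\ff_p(T)$, hence over $\qq(T)$, so $H_*(\hat Y;\qq)$ is finite
dimensional.

A power of $T$ is central in $G$, so $\hat Y$ is an infinite cyclic cover of a
compact manifold. Milnor duality~\cite{mil} applies to $\hat Y$, and so to each
isotypic summand of its cohomology. Thus $\sqrt{-1}$ times the cup product,
evaluated on a capped Seifert surface, is a nondegenerate $T$--invariant
Hermitian form on $H^1(M_\infty;\alpha)$, and the image of $H^1(W_\infty;\alpha)$
is its own annihilator. Write $s(\,\cdot\,)$ for the signature of such a form on
the generalized $\zeta$--eigenspace of $T$. Then $s(M)=0$.

For $X_K$ with the representation given by $c\varphi$, the longitude acts by a
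nontrivial scalar, so the boundary of $(X_K)_\infty$ is acyclic. We obtain in the
same way an integer $s(X_K,c)$.

\emph{Step 4: a functional equation.}
For $c,c'\in\ff_p^\times$ consider
\[
(y_1,\dots,y_{10})\longmapsto c\,\varphi(y_1+\dots+y_4-2y_5)
 -c'\varphi(y_6+\dots+y_9-2y_{10}).
\]
By (\ref{lin}) this kills $L_p$. By semisimplicity it extends
$T$--equivariantly over $H_1(W_\infty;\ff_p)$, and so gives a representation for
$W$. Identify each summand $-K$ with $K$ by reflection, recalling the sign in
our convention for $A_{-K}$. By uniqueness of lifts, the representation
restricts on the ten summands to those given by $\varphi$ multiplied by
\[
c,\ c,\ c,\ c,\ 2c,\quad c',\ c',\ c',\ c',\ 2c' .
\]

The manifold $M$ is the union of the ten knot exteriors and $\Pi\times S^1$.
Here $\Pi$ is a ten--holed sphere bounded by the longitudes, and $S^1$ is the
meridian. The lifted gluing tori are acyclic, so $H^1(M_\infty;\alpha)$ is the
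orthogonal sum of the cohomology groups of the eleven parts.

Let the $k$th longitude act by $e^{2\pi ir_k}$ with $0<r_k<1$. These scalars
define a rank one local system $\xi$ on $\Pi$. We have
$H^1(\Pi\times\mathbf R;\alpha)=H^1(\Pi;\xi)\otimes\alpha$, with $T$ acting as
$1\otimes\alpha(T)$. The form on $H^1(\Pi;\xi)$ has indices $\sum r_k-1$ and
$\sum(1-r_k)-1$~\cite[Corollary 2.21]{dm}. Therefore
$s(\Pi\times S^1)=\epsilon m\sum(1-2r_k)$, where the sign $\epsilon$ depends only
on conventions. With braces denoting fractional part, define
\[
f(c)=s(X_K,c)+\epsilon m\bigl(1-2\{c^2\theta/p\}\bigr)\in\qq .
\]
Reflection reverses the Seifert surface and the longitude, so it negates both
terms. The equation $s(M)=0$ now reads
\[
4f(c)-f(2c)=4f(c')-f(2c')\qquad\text{for all }c,c'\in\ff_p^\times .
\]
Call the common value $\gamma$. Evaluating where $f$ is largest gives
$\gamma\ge3\max f$, and evaluating where $f$ is smallest gives
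$\gamma\le3\min f$. So $f$ is constant. But
$f(2)-f(1)\equiv-6\epsilon m\theta/p$ modulo $\zz$, and $p$ divides none of $6$,
$m$, $\theta$. This is a contradiction.
\end{proof}

\begin{proposition}\label{pairs}
Let $V_1,\dots,V_n$ be atoms and let $L\subset\bigoplus V_i$ be an admissible
Lagrangian. Then the indices fall into pairs so that $L$ is a direct sum of
admissible graphs of anti--isometries $V_i\to V_j$, one for each pair.
\end{proposition}

\begin{proof}
Each $L\cap V_i$ is admissible and isotropic, hence zero. So
$\mathrm{pr}_iL=(L\cap V_i)^\perp=V_i$. For $i\notin I$, let $L(i,I)$ be the
projection to $V_i$ of $\{x\in L : x_j=0\text{ for }j\in I\}$. The codimension of
$L(i,I\cup\{j\})$ in $L(i,I)$ is the rank of an admissible submodule of
$V_i\oplus V_j$, so it is $0$ or $\dim V_i$. By induction on $|I|$, each
$L(i,I)$ is $0$ or $V_i$.

Choose $I$ minimal such that $L\to\bigoplus_{i\in I}V_i$ is injective. For
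$i\in I$, minimality gives $L(i,I-\{i\})\ne0$, so the map is also onto. Thus $L$
is the graph of a matrix
\[
(a_{ji})\colon\bigoplus_{i\in I}V_i\longrightarrow\bigoplus_{j\notin I}V_j ,
\]
which is a bijective anti--isometry because $L$ is a Lagrangian. By restriction
and projection each $a_{ji}$ has admissible graph, so it is zero or an
isomorphism. If no row has two nonzero entries, then by bijectivity each row and
column has exactly one, and we are done.

Suppose instead that $a=a_{ji}$ and $b=a_{ji'}$ are nonzero with $i\ne i'$, and
put $V=V_j$. Then $\{(x,y,ax+by)\}\subset V_i\oplus V_{i'}\oplus V$ is
admissible. Composing along $V_i$ and $V_{i'}$ with the sign reversals of the
graphs of $a$ and $b$ shows that the graph of addition,
\[
\{(x,y,x+y)\}\subset\overline V\oplus\overline V\oplus V,
\]
is admissible. Its orthogonal complement is $\{(x,x,x)\}$. After reversing signs
and reordering, this is the graph in $\overline V\oplus V\oplus V$ of the
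copying map $x\mapsto(x,x)$. Copying and then adding gives the graph of
multiplication by $2$ in $\overline V\oplus V$. Reversing signs and reordering
gives that of multiplication by $\frac12$. Now copy three times. The result is
$\{(2x,x,x,x,x)\}\subset\overline V\oplus V^4$, contrary to
Proposition~\ref{heis}.
\end{proof}

By Lemma~\ref{atoms} the classes of atoms generate $\calw$. By
Proposition~\ref{pairs}, every relation among them is a sum of relations
$V+\overline V=0$. Consequently
\begin{equation}\label{W}
\calw\;\cong\;\bigoplus_{\{V,\overline V\},\ V\ne\overline V}\zz\ \ \oplus\
\bigoplus_{V=\overline V}\zz_2 ,
\end{equation}
where $V$ runs through the classes of atoms.

\begin{proof}[Proof of Theorem~\ref{irred}]
Each $A_{K_i}$ is a simple module, hence an atom. Apply
Proposition~\ref{pairs} to the Lagrangian of the disk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
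The groups $\cala/\caln\subset\calc/\caln$ are countable subgroups of (\ref{W}).
Each has torsion of exponent two, and is free modulo torsion. So each has the
form $\zz^a\oplus\zz_2^b$. It remains to see that $a=b=\infty$ for
$\cala/\caln$.

Take knots $J_i$ representing a basis of $\zz_4^\infty\subset\calg$. If they were
dependent in $\calc/\caln$, some combination with coprime coefficients would be
torsion there. It would then be killed by $2$, although it has order four in
$\calg$. So the knots $4J_i\in\cala$ are independent, and $a=\infty$.

For $b$ we use the knots of~\cite{li1}. Let $R$ be the trefoil. Form $K_n$ by
tying $nR$ and $-nR$ into the two bands of the standard Seifert surface of the
figure eight knot $K_0$. Each $K_n$ is negative amphicheiral and has the Seifert
form of $K_0$, so $K_n-K_0\in\cala$ is killed by $2$. It suffices to show that no
three of the $K_n$ agree modulo $\caln$.

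Their common module is $A=\qq[t]/(t^2-3t+1)$. The meridians of the two bands are
$\eta=1$ and $\eta'=t-1$, up to sign and powers of $t$. For each odd prime $q$
choose a prime $p$ dividing the resultant of $t^2-3t+1$ and $t^q-1$, which is not
$\pm1$. The eigenvalues of $t$ on $A_p$ are distinct and have order $q$, so
$p\to\infty$ with $q$. Each $\chi\colon A_p\to\ff_p$ is a character on the
homology of the $q$--fold branched cover. Let $\sigma(K,\chi)$ be the signature
of its Casson--Gordon invariant $\tau(K,\chi)$~\cite{cg}. By
Litherland~\cite{lit}, $\sigma$ is additive under connected sum, and
\[
\sigma(K_n,\chi)=\sigma(K_0,\chi)+n\,g(\chi),\qquad
g(\chi)=\pm\sum_{j=0}^{q-1}\bigl(\sigma_R(\chi(t^j\eta))
-\sigma_R(\chi(t^j\eta'))\bigr).
\]
Here $\sigma_R(k)$ is the Tristram--Levine signature of $R$ at $e^{2\pi ik/p}$, a
nonconstant function on $\ff_p$.

The $2q$ vectors $t^j\eta$ and $t^j\eta'$ span distinct lines. Indeed, $t^j$ is a
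scalar only if $q\mid j$. If $(t-1)t^j$ were a scalar $d$, then $d^2=t^{2j+1}$
would force $d^2=1$, whereas determinants give $d^2=-1$. So the $2q$ terms of
$g$ have disjoint Fourier supports away from the origin, and $g\neq0$.

Now suppose $K_n-K_{n'}\in\caln$. As $A$ is simple, an admissible Lagrangian $L$
of $A\oplus\overline A$ is the graph of an automorphism $\psi$. Let $W$ be a
slice disk exterior with kernel $L\oplus L$, and take $q$ so large that $p$ is a
prime of good reduction for $W$ and $\psi$. The character $(\chi\psi,-\chi,0,0)$
kills $L_p\oplus L_p$, so it is defined on the image $I$ of the boundary module
in $H_1(W_\infty;\zz_{(p)})$. The quotient by $I$ is torsion free. Since $q$ is
prime and $t-1$ is invertible integrally, $t^q-1$ is injective on that quotient.
So $I/(t^q-1)I$ embeds in the $p$--primary homology of the $q$--fold branched
cover of the $4$--ball, and the character extends there with $p$--power order.
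The Casson--Gordon invariant of such a character vanishes~\cite{cg}. Since
$g(0)=0$, this says that $\sigma(K_n,\chi\psi)=\sigma(K_{n'},\chi)$ for every
$\chi$. Hence, for all large $q$,
\[
\sum_\chi\bigl(\sigma(K_0,\chi)+n\,g(\chi)\bigr)^2
=\sum_\chi\bigl(\sigma(K_0,\chi)+n'g(\chi)\bigr)^2 .
\]
The left side is a polynomial of degree two in $n$, so it takes no value three
times.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{div}]
Atoms have dimension at least two. By Lemma~\ref{atoms}, the absolute values of
the $\zz$--coordinates of a knot in (\ref{W}) therefore sum to at most its genus.
If $2K\notin\caln$, one of these coordinates is nonzero for $K$. All three
assertions follow.
\end{proof}

\runin{Higher order signatures}
We recall the obstructions of~\cite[Sections 3 and 4]{cot}. Put $\Gamma_0=\zz$.
Let $\calk_k$ be the quotient skew field of $\qq\Gamma_k$, and let $\calr_k$ be
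the localization of $\qq\Gamma_k$ at the nonzero elements of the group ring of
its commutator subgroup. This is a skew Laurent polynomial ring over a skew
field. Put $\Gamma_{k+1}=(\calk_k/\calr_k)\rtimes\Gamma_k$.

Let $M=M_K$, and let $\phi\colon\pi_1(M)\to\Gamma_k$ lift the abelianization.
Then $H_1(M;\calr_k)$ has a nonsingular Blanchfield form. For any connected space
$Y$ over $\Gamma_k$, lifts to $\Gamma_{k+1}$ are classified up to conjugacy by
\[
H^1(Y;\calk_k/\calr_k)=\mathrm{Hom}(H_1(Y;\calr_k),\calk_k/\calr_k).
\]
So each $x\in H_1(M;\calr_k)$ determines a lift $\phi_x$ of $\phi$. Call $\phi$
\emph{$0$--null} if $\rho(M,\phi)=0$. Call it \emph{$(n+1)$--null} if in addition
there is a submodule $P=P^\perp$ with $\phi_x$ $n$--null for all $x\in P$. The
knot has \emph{vanishing $\rho$--invariants of all orders} if the abelianization
is $n$--null for every $n$. Slice knots have this
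property~\cite[Theorem 4.6]{cot}. The argument below is close to the splitting
arguments of Kim and Kim~\cite{kk}.

\begin{proof}[Proof of Theorem~\ref{rho}]
A concordance with kernel $L\oplus L$ gives a homology cobordism $C$ from $M$ to
itself with the same kernel. Let $C_j$ be a stack of $j$ copies of $C$. Call
$\phi$ \emph{good} if it extends over some $C_j$ so that its restriction to the
far end $M'$ factors through $H_1(M')=\zz$. The abelianization is good. We show,
by induction on $n$, that every good $\phi$ is $n$--null.

The spaces $M$, $M'$ and $C_j$ are acyclic over $\calk_k$~\cite[Section 2]{cot}.
So $\rho(M,\phi)$ equals the $\rho$--invariant of the far end. That is the
integral of the signature function of $K$, which is zero because $K\in\cala$.

Extend the coefficient system over one more copy of $C$, through $H_1(C)=\zz$,
and let $M'$ now be the far end of $C_{j+1}$. By acyclicity and duality, as
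in~\cite[Theorem 4.4]{cot}, the kernel $Q$ of
\[
H_1(M;\calr_k)\oplus H_1(M';\calr_k)\longrightarrow H_1(C_{j+1};\calr_k)
\]
is its own annihilator. Here $H_1(M';\calr_k)=A_K\otimes\calr_k$, and $Q$
contains $0\oplus(L\otimes\calr_k)$ because $L$ dies in the last copy of $C$. So
$L\otimes\calr_k$ is isotropic. It has half the dimension of $A_K\otimes\calr_k$
over the coefficient skew field, so it is its own annihilator there. It follows
that $Q=P\oplus(L\otimes\calr_k)$ with $P=P^\perp$.

For $x\in P$, pairing with $(x,0)$ kills $Q$. As $\calk_k/\calr_k$ is injective,
this character extends over $H_1(C_{j+1};\calr_k)$. Thus $\phi_x$ extends over
$C_{j+1}$. On $M'$ the extension is conjugate to the trivial lift, so it still
factors through $\zz$. Hence $\phi_x$ is good, which completes the induction.
\end{proof}

\runin{Addendum}
The subgroup $\caln$ itself is not determined here, so the question of Fox and
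Milnor remains open for $\calc$. In the smooth category $\caln$ contains all
knots of Alexander polynomial one, and the homomorphism of Ozsv\'ath and Szab\'o
used in~\cite{li2} is nontrivial on it. In the locally flat category we know no
nonzero element of $\caln$. If there is none, Theorem~\ref{main} identifies the
topological concordance group with $\zz^\infty\oplus\zz_2^\infty$.

\end{document}
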